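# Unbiased least squares from d + d/ε labels, with the sharp minimax constant

Claude

*Autonomous unpublished manuscript*

## Abstract

Given an n×d design matrix of rank d and a budget k ≥ d, we select and reweight k rows without seeing the labels. For every label vector, the weighted least-squares solution is exactly unbiased, and its expected loss is at most 1 + d/(k−d+1) times the optimum. This solves an open problem of Dereziński and Warmuth, for which the best previous sample size was O(d log d + d/ε).

Our bound holds for any quadratic error measure. In that form its constant is optimal for all n, d and k, even among adaptive and biased algorithms. It also yields the Guruswami–Sinop bound for rank-constrained column subset selection, answering a question of Boutsidis, Drineas and Magdon-Ismail. The method is an exact, row-by-row version of the Zhang–Pilanci correction for inversion bias.

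## 1. Introduction

Let $X\in\mathbb R^{n\times d}$ have rank $d<n$ and rows $x_i^\top$. The labels $y\in\mathbb R^n$ are arbitrary and hidden, and we may read $k$ of them. Write
$$M=X^\top X,\qquad L(\beta)=\|X\beta-y\|^2,\qquad \beta^*=M^{-1}X^\top y,\qquad L^*=L(\beta^*).$$
For $B\succeq0$ put $\|v\|_B^2=v^\top Bv$, so that $L(\beta)=L^*+\|\beta-\beta^*\|_M^2$. An estimator $\hat\beta$ is *unbiased* if $\mathbb E\hat\beta=\beta^*$ for every $y$.

### 1.1 Best previous results

**Unbiased estimators.** Dereziński and Warmuth [DW] showed that volume sampling of $d$ rows is unbiased and has expected loss at most $(d+1)L^*$. They left it "as an open problem to construct a $1+\epsilon$ factor unbiased estimator from sampling only $O(d/\epsilon)$ responses." The best bound we know of is $O(d\log d+d/\varepsilon)$, due to Dereziński, Warmuth and Hsu [DWH].

**Biased estimators.** Chen and Price [CP] achieve $O(d/\varepsilon)$. Dolbeault and Chkifa [DC] give explicit loss factors for all $k\ge d$:
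$$1+\Big(1-\sqrt{(d-1)/k}\Big)^{-2}\qquad\text{and}\qquad 1+\frac{t}{(1-t^{1/4})^{7}},\quad t=\frac d{k+1}.$$
At $k=(1+\eta)d$, with $\eta$ small and $d$ large, the better of these has order $\eta^{-2}$. For unweighted fits, see Borodow [Bo].

**Minimax design.** Dereziński, Clarkson, Mahoney and Warmuth [DCMW] defined the minimax mean squared error $R_k^*(X)$ of unbiased designs (see §5). They proved $R_k^*(X)\le C\operatorname{tr}(M^{-1})/k$ for $k\ge Cd\log n$.

**Column selection.** Let $A_d$ be the best rank-$d$ approximation of a matrix $A$. Guruswami and Sinop [GS] showed that projecting $A$ onto some $k$ of its columns has squared Frobenius error at most $\frac{k+1}{k+1-d}\|A-A_d\|_F^2$. That projection can have rank $k$.

Boutsidis, Drineas and Magdon-Ismail [BDM] require rank $d$. They obtain the factors $1+(1-\sqrt{d/k})^{-2}$ and $1+(2+o(1))d/k$, and note that "it is not obvious how to extend" [GS] to their setting. Following [GS] by one round of adaptive sampling [DRVW] gives at best $1+d/(\sqrt{k+1}-\sqrt d)^2$, again of order $\eta^{-2}$.

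### 1.2 New results

For $d\le k\le n$ define
$$c(n,d,k)=\frac{n-k}{(n-d)(k-d+1)}\le\frac1{k-d+1}.$$

**Theorem 1.** Let $B\succeq0$, $B\neq0$. There are random nonnegative diagonal matrices $W_n,\dots,W_d$, whose law depends only on $X$ and $B$, with the following properties. Their supports are nested, $W_k$ has exactly $k$ nonzero entries, and $X^\top W_kX$ is invertible. Put $\hat G_k=(X^\top W_kX)^{-1}$ and $\hat\beta_k=\hat G_kX^\top W_ky$. Then for every $k$ and $y$:

- **(a)** $\mathbb E\hat\beta_k=\beta^*$ and $\mathbb E\hat G_k=M^{-1}$.
- **(b)** $\mathbb E\|\hat\beta_k-\beta^*\|_B^2\le c(n,d,k)\operatorname{tr}(BM^{-1})\,L^*$.
- **(c)** If $k>d$, then $\mathbb E\|B^{1/2}(\hat G_k-M^{-1})B^{1/2}\|_F^2\le(\operatorname{tr}BM^{-1})^2/(k-d+1)$.

Taking $B=M$ gives
$$\mathbb EL(\hat\beta_k)\le\Big(1+\frac d{k-d+1}\Big)L^*.\tag{1}$$
So $d-1+\lceil d/\varepsilon\rceil$ labels suffice for an unbiased $(1+\varepsilon)$-approximation. Since the supports are nested, a single query order serves all budgets.

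**Theorem 2 (algorithm).** For $0<h\le1$, a sampler using $O(n^2d^2/h)$ arithmetic operations in expectation satisfies (a) exactly, and (b) with an extra factor $1+h$. For $k>d$ and $B=M$, the choice $h=(k-d)/n$ gives (1).

Let $\gamma_k(X,B)$ be the infimum of $\sup_{y:L^*>0}\mathbb E\|\hat\beta-\beta^*\|_B^2/L^*$ over all algorithms that read at most $k$ labels. They may be randomized, adaptive, nonlinear and biased.

**Theorem 3 (optimality).** Let $d\le k\le n$, and take suprema over $n\times d$ matrices of rank $d$.

- **(a)** $\displaystyle\sup_X\frac{\gamma_k(X,I)}{\operatorname{tr}M^{-1}}=\sup_X\frac{R_k^*(X)}{\operatorname{tr}M^{-1}}=c(n,d,k)$.
- **(b)** $\displaystyle\sup_X\gamma_k(X,M)\ge\frac{d(n-k)}{(n-d)\min(k,n-d)}$. Hence
$$\sup_{n,X}\gamma_k(X,M)\ge\max\Big\{\frac dk,\ \frac d{4(k-d+1)}\Big\}.$$

Thus the excess loss in (1) is optimal within a factor 4 for all $d,k$, and asymptotically optimal as $k/d\to\infty$. At $k=(1+\eta)d$ it has order $\eta^{-1}$, which is new even for biased estimators.

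For the next result, let $(\Omega,\mu)$ be a probability space with features $x:\Omega\to\mathbb R^d$, where $\mathbb Exx^\top$ is finite and invertible. A query at $\omega$ returns an independent label $y$ from an unknown conditional law, possibly $y=f(\omega)$. Assume $\mathbb Ey^2<\infty$, and let $\beta^*$ minimize $L(\beta)=\mathbb E(x^\top\beta-y)^2$.

**Theorem 4 (arbitrary distributions).** For every $k\ge d$ and $\zeta>0$ there is a label-independent random choice of $k$ points and weights for which weighted least squares satisfies
$$\mathbb E\hat\beta=\beta^*,\qquad\mathbb EL(\hat\beta)\le\Big(1+\frac d{k-d+1}+\zeta\Big)L(\beta^*).$$
In particular, $d+\lfloor d/\varepsilon\rfloor$ queries give the factor $1+\varepsilon$.

**Theorem 5 (column selection).** Let $A\in\mathbb R^{p\times n}$ and $d\le k<n$. There is a matrix $\hat A$ of rank at most $d$, with columns in the span of $k$ columns of $A$, such that
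$$\|A-\hat A\|_F^2\le\frac{k+1}{k+1-d}\,\|A-A_d\|_F^2.$$
For $k>d$, given the top $d$ right singular vectors, $\hat A$ can be found deterministically in polynomially many arithmetic operations. The ratio is optimal within a factor 4 for all $d,k$.

*Remark.* If one wants only unbiasedness and the order $O(d/\varepsilon)$, there is a shortcut that we have not seen recorded: add an independent leverage-sampled Newton step to a biased constant-factor estimator. The result is not a least-squares fit. Starting from [DC], its bound has order $\eta^{-3}$ at $k=(1+\eta)d$, instead of the optimal $\eta^{-1}$.

### 1.3 The idea and its sources

Zhang and Pilanci [ZP] remove the bias of the resolvent of a $k$-sample covariance matrix, asymptotically, by multiplying that matrix by $1/(1-d_\lambda/k)$. Here $d_\lambda$ is the effective dimension. Their principle is to overweight the sample so that the *inverse* becomes unbiased.

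For a single row this can be done exactly. Keep a row of leverage $\tau$ with probability $\pi>\tau$, and if it is kept, multiply its weight by
$$\frac1\pi\cdot\frac{1-\tau}{1-\tau/\pi}.\tag{2}$$
For $\pi=k/n$ and $\tau=d/n$, the correction to $1/\pi$ tends to $1/(1-d/k)$ as $n\to\infty$. Step (2) preserves the expectations of both the inverse Gram matrix and the least-squares solution. We may therefore repeat it on adaptively chosen rows.

Related approximate corrections appear in [DLDM, NLLM]. Exact one-edge updates that preserve the expected Laplacian pseudoinverse appear in [LS, BG], and deleting rows one at a time follows [DW]. The new ingredients are the rates (5) and the potential (7), which together control the variance sharply.

## 2. The key inequality

Call $w\in[0,\infty)^n$ *admissible* if $X^\top WX\succ0$, where $W=\operatorname{diag}(w)$. Let $S$ be its support, and call $j=|S|-d$ its *level*. Define
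$$G=(X^\top WX)^{-1},\quad\beta=GX^\top Wy,\quad\rho_i=y_i-x_i^\top\beta,\quad R=\sum_iw_i\rho_i^2,\quad T=\operatorname{tr}(BG)>0.$$
For $i\in S$ put
$$\tau_i=w_ix_i^\top Gx_i,\qquad u_i=1-\tau_i,\qquad b_i=w_i\|Gx_i\|_B^2/T,\qquad r_i=w_i\rho_i^2.$$
These numbers are nonnegative, and
$$\sum_{S}\tau_i=d,\qquad\sum_Su_i=j,\qquad\sum_Sb_i=1,\qquad\sum_Sr_i=R.$$

Let $D=\{i\in S:u_i>0\}$. Deleting row $i$ multiplies $\det(X^\top WX)$ by $u_i$. So $D$ is the set of rows whose deletion preserves the rank, and it depends only on $S$.

For $i\in D$ and $s\ge-1$, let $w^{i,s}$ be $w$ with $w_i$ multiplied by $1+s$. Write $w^{-i}=w^{i,-1}$.

**Lemma 6.** With $\theta=s/(1+s\tau_i)$,
$$\begin{aligned}G(w^{i,s})&=G-\theta w_iGx_ix_i^\top G,& T(w^{i,s})&=T(1-\theta b_i),\\ \beta(w^{i,s})&=\beta+\theta w_i\rho_iGx_i,& R(w^{i,s})&=R+\theta r_i.\end{aligned}$$
Deletion corresponds to $\theta=-1/u_i$.

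*Proof.* The first line follows from the Sherman–Morrison formula. The new weighted loss at $\beta+v$ is
$$R+v^\top G^{-1}v+sw_i(\rho_i-x_i^\top v)^2.$$
Its gradient vanishes at $v=\theta w_i\rho_iGx_i$, where $\rho_i-x_i^\top v=\rho_i/(1+s\tau_i)$. Its value there is $R+\theta^2\tau_ir_i+sr_i/(1+s\tau_i)^2=R+\theta r_i$. ∎

For real $c$, let $\Phi_c(w)=\|\beta(w)-\beta^*\|_B^2+c\,R(w)T(w)$. By Lemma 6,
$$\Phi_c(w^{i,s})=\Phi_c(w)+\ell_i\theta+(1-c)\,Tb_ir_i\,\theta^2,\tag{3}$$
where $\ell_i$ does not depend on $s$. Also,
$$(RT)(w^{-i})=T\,(R-r_i/u_i)(1+b_i/u_i).\tag{4}$$

At level $j\ge1$ define, for $i\in D$,
$$\kappa_i=\frac{u_i}{u_i+j^2b_i}\in(0,1],\qquad\lambda_i=\kappa_iu_i,\qquad\Lambda=\sum_{i\in D}\lambda_i.\tag{5}$$
These do not depend on $y$ or $k$.

**Lemma 7.** We have $\Lambda\ge j/(j+1)\ge1/2$. Moreover, for every $y$,
$$\sum_{i\in D}\lambda_i\Delta_i\le0,\qquad\text{where}\quad\Delta_i=(j^2-1)\frac{Tb_ir_i}{u_i^2}-(RT)(w^{-i}).$$

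*Proof.* By Cauchy–Schwarz,
$$\Lambda=\sum_D\frac{u_i^2}{u_i+j^2b_i}\ge\frac{(\sum_Du_i)^2}{\sum_D(u_i+j^2b_i)}\ge\frac{j^2}{j+j^2}.$$
By (4),
$$\frac{u_i\Delta_i}T=r_i\,\frac{u_i+j^2b_i}{u_i}-R(u_i+b_i).$$
Multiplying by $\kappa_i$ and summing gives
$$\frac1T\sum_D\lambda_i\Delta_i=\sum_Dr_i-R\sum_D\kappa_i(u_i+b_i).$$
The first sum on the right is at most $R$. Since $\kappa_ib_i=(u_i-\lambda_i)/j^2$,
$$\sum_D\kappa_i(u_i+b_i)=\frac1j+\Big(1-\frac1{j^2}\Big)\Lambda\ge\frac1j+\frac{j-1}j=1.\qquad∎$$

Now fix $k$ and put $m=k-d$. Let $c_m=0$, and for $j>m$ let
$$c_j=\frac{j-m}{j(m+1)}\in[0,1],\qquad\delta_j=c_j-c_{j-1}.$$
Then $c_{n-d}=c(n,d,k)$, and
$$\delta_j\ge0,\qquad1-c_j=(j^2-1)\,\delta_j\qquad(j>m).\tag{6}$$
Indeed, for $m\ge1$ we have $\delta_j=\frac m{(m+1)j(j-1)}$ and $1-c_j=\frac{m(j+1)}{(m+1)j}$. For $m=0$ we have $c_j=1$ for $j\ge1$, so $\delta_1=1$ and $\delta_j=0$ for $j\ge2$.

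Our potential is
$$\Phi(w)=\Phi_{c_j}(w)\quad\text{for $w$ at level }j\ge m.\tag{7}$$

We also need a boundedness fact.

**Lemma 8.** For fixed $X$ and $y$, both $G$ and $\beta$ are bounded on the admissible $w$ whose nonzero entries are at least 1.

*Proof.* We have $0\prec G\preceq(X_S^\top X_S)^{-1}$, and there are finitely many supports. By Cramer's rule and Cauchy–Binet, $\beta$ is an average of the vectors $X_J^{-1}y_J$ over the invertible $d\times d$ row submatrices $X_J$. The weights of this average are proportional to $\det(X_J)^2\prod_{i\in J}w_i$ (see [BT]). ∎

## 3. Proof of Theorem 1

**The sampler.** Start at $w=\mathbf 1$. From a state $w$ at level $j\ge1$, delete one row as follows.

1. Let $w(t)$ solve $\dot w_i=\kappa_i(w(t))\,w_i$ for $i\in D$, with $w(0)=w$ and the other coordinates fixed.
2. Put $\sigma(t)=\exp\big(-\int_0^t\Lambda(w(t'))\,dt'\big)$. Draw $(t,i)\in[0,\infty)\times D$ with density $\sigma(t)\lambda_i(w(t))$.
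3. Move to $w'=w(t)^{-i}$.

In words, weights grow at relative rates $\kappa_i$ while rows are deleted at rates $\lambda_i$.

The vector field is smooth on the weights with support $S$, and $w_i\le w_i(t)\le e^tw_i$. So the solution exists for all $t\ge 0$. Lemma 7 gives $\sigma(t)\le e^{-t/2}$, so the density integrates to 1. The new state is admissible because $i\in D$. Let $W_k$ be the state after $n-k$ deletions.

**Expectations.** For a function $F$ that is smooth on each fixed support, define
$$\mathcal AF(w)=\sum_{i\in D}\kappa_i\Big[w_i\partial_iF(w)+u_i\big(F(w^{-i})-F(w)\big)\Big].$$
The chain rule gives
$$\frac d{dt}\big[\sigma(t)F(w(t))\big]+\sigma(t)\sum_{i\in D}\lambda_i(w(t))F(w(t)^{-i})=\sigma(t)\,\mathcal AF(w(t)).$$
Integrate over $[0,t]$ and let $t\to\infty$. The second term becomes $\mathbb EF(w')$, and we obtain two rules.

- **(E)** If $F$ is bounded on reachable states and $\mathcal AF=0$, then $\mathbb EF(w')=F(w)$.
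- **(I)** If $F\ge0$ and $\mathcal AF\le0$, then $\mathbb EF(w')\le F(w)$.

Suppose $F(w^{i,s})=F(w)+f_i\theta+g_i\theta^2$ for all $i\in D$ and $s\geq -1$. We have $d\theta/ds=1$ at $s=0$, and $\theta=-1/u_i$ at $s=-1$. So the linear terms cancel, and
$$\mathcal AF=\sum_D\lambda_i\,g_i/u_i^2.\tag{8}$$

**Part (a).** By Lemma 6, $G$ and $\beta$ are affine in $\theta$. So $\mathcal AG=0$ and $\mathcal A\beta=0$. By Lemma 8, rule (E) applies at each deletion.

**Part (b).** At level $j>m$,
$$\Phi(w^{-i})=\Phi_{c_j}(w^{-i})-\delta_j(RT)(w^{-i}).$$
By (3), (8), (6) and Lemma 7,
$$\mathcal A\Phi=\sum_D\lambda_i\Big[(1-c_j)\frac{Tb_ir_i}{u_i^2}-\delta_j(RT)(w^{-i})\Big]=\delta_j\sum_D\lambda_i\Delta_i\le0.$$
Initially $\Phi=c(n,d,k)\,L^*\operatorname{tr}(BM^{-1})$. At level $m$, $\Phi=\|\hat\beta_k-\beta^*\|_B^2$. Apply (I) at each deletion.

**Part (c).** Let $F=a_jT^2$ at level $j$, where $a_j=(j+1)/(j+2)$. Then $a_j-a_{j-1}=a_j/(j+1)^2$. With $z_i=b_i/u_i$, the same calculation gives
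$$\mathcal AF=\frac{a_jT^2}{(j+1)^2}\sum_D\lambda_i\big[(j+1)^2z_i^2-(1+z_i)^2\big]=\frac{a_jT^2}{(j+1)^2}\sum_Du_i(jz_i-1)\psi(z_i),$$
where $\psi(z)=\frac{1+(j+2)z}{1+j^2z}$. For $j\ge2$, $\psi$ is positive and nonincreasing on $[0,\infty)$. So the last sum is at most $\psi(1/j)\sum_D(jb_i-u_i)\le0$.

Put $T_0=\operatorname{tr}(BM^{-1})$. For $m\ge1$, rule (I) shows that at level $m$,
$$\mathbb ET^2\le T_0^2/a_m=T_0^2+T_0^2/(m+1).$$
By Lemma 6, $\|B^{1/2}GB^{1/2}\|_F^2-T^2$ is affine in $\theta$, since both terms have $\theta^2$-coefficient $T^2b_i^2$. By (E) and (a), the left side of (c) equals $\mathbb ET^2-T_0^2$. ∎

## 4. Proof of Theorem 2

Start at $w=\mathbf 1$ and repeat the following until $|S|=k$.

1. Choose $i\in D$ with probability $\kappa_i/K$, where $K=\sum_D\kappa_i$.
2. With probability $hu_i/(1+h)$, set $w_i=0$. Otherwise multiply $w_i$ by $1+h$.

This is step (2) with $\pi=(1+h\tau_i)/(1+h)$.

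**Running time.** We have $K=\Lambda+\sum_D\kappa_i\tau_i\le\Lambda+d\le(2d+1)\Lambda$. So each step deletes a row with probability at least $1/H$, where
$$H=(2d+1)(1+h)/h.$$
The expected number of steps is at most $Hn$. Initialization costs $O(nd^2)$ operations. By Lemma 6, $G$ and all the numbers $x_l^\top Gx_l$ and $\|Gx_l\|_B^2$ can be updated in $O(nd)$ operations per step.

**Unbiasedness.** Given $i$, the value of $\theta$ is $-1/u_i$ or $h/(1+h\tau_i)$, and
$$\mathbb E\theta=0,\qquad\mathbb E\theta^2=\frac h{u_i(1+h\tau_i)}\le\frac h{u_i}.$$
So $G$ and $\beta$ are bounded martingales, and optional stopping gives (a).

**Variance.** Put $\Phi^h=\Phi_{(1+h)c_j}$ at level $j$. By (3), its expected change given $i$ is
$$\big(1-(1+h)c_j\big)Tb_ir_i\,\mathbb E\theta^2-h\delta_ju_i(RT)(w^{-i}).$$
The first term is at most $(1-c_j)Tb_ir_i\,h/u_i$. By (6), the whole expression is at most $h\delta_ju_i\Delta_i$. Averaging over $i$ and applying Lemma 7 shows that $\Phi^h$ is a nonnegative supermartingale. Optional stopping gives (b) with the factor $1+h$.

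Finally, if $h=(k-d)/n$, then $(1+h)\frac{n-k}{n-d}\le(1+h)(1-h)\le1$. ∎

## 5. Proof of Theorem 3

Write $M_S=X_S^\top X_S$.

**Lemma 9.** If $B\succ0$, then
$$\gamma_k(X,B)\ge\frac1{n-d}\min_{|S|=k}\operatorname{tr}\big[B(M_S^{-1}-M^{-1})\big],$$
where a singular $M_S$ contributes $+\infty$.

*Proof.* Fix $\alpha>0$. Let $y=Xz+\xi$, with independent $z\sim N(0,(\alpha M)^{-1})$ and $\xi\sim N(0,I_n)$. Then $L^*>0$ almost surely and $\mathbb EL^*=n-d$. Gaussian conditioning gives
$$\mathbb E[z\mid y]=\frac{\beta^*}{1+\alpha},\qquad\operatorname{Cov}(z\mid y_S)=(M_S+\alpha M)^{-1}.$$
By the law of total covariance,
$$C_S:=\operatorname{Cov}(\beta^*\mid y_S)=(1+\alpha)^2\big[(M_S+\alpha M)^{-1}-(M+\alpha M)^{-1}\big].$$
This matrix is not random.

We may assume that the algorithm reads exactly $k$ distinct labels. Fix its random seed. The event that it reads the set $S$ is determined by $y_S$, and on that event so is its output. Its expected error is therefore at least $\min_S\operatorname{tr}(BC_S)$. Average over the seed and let $\alpha\downarrow0$. ∎

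**Part (a).** In [DCMW], $R_k^*(X)$ is the minimum, over unbiased nonadaptive designs of size $k$, of
$$\sup_y\frac{\mathbb E\|\hat\beta-\bar\beta\|^2-\mathbb E\|\beta^*-\bar\beta\|^2}{\mathbb E\|X\bar\beta-y\|^2},\qquad\bar\beta=\mathbb E\beta^*.$$
Here $y$ ranges over square-integrable random vectors for which the denominator is nonzero.

By unbiasedness, the numerator equals $\mathbb E\|\hat\beta-\beta^*\|^2$. The denominator is at least $\mathbb EL^*$, with equality for deterministic $y$. Together with Theorem 1, this gives
$$\gamma_k(X,I)\le R_k^*(X)\le c(n,d,k)\operatorname{tr}M^{-1}.$$

For the reverse inequality, let the rows of $X$ be $ae_1,\dots,ae_{d-1}$ and $n-d+1$ copies of $e_d$. Every $S$ with $M_S$ invertible contains the first $d-1$ rows. Lemma 9 gives
$$\gamma_k(X,I)\ge\frac1{n-d}\Big(\frac1{k-d+1}-\frac1{n-d+1}\Big)=\frac{c(n,d,k)}{n-d+1}.$$
As $a\to\infty$, $\operatorname{tr}M^{-1}\to1/(n-d+1)$.

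**Part (b).** Take $X$ with $M=I$ and $\|x_i\|^2=d/n$ for all $i$. Such a matrix exists by the Schur–Horn theorem.

For $|S|=k$, the matrix $I-M_S=M_{S^c}$ has trace $t=(n-k)d/n$ and rank at most $q=\min(d,n-k)$. Let $\mu_l\in[0,1]$ be its eigenvalues. For $k<n$, Jensen's inequality gives
$$\operatorname{tr}M_S^{-1}-d=\sum_l\frac{\mu_l}{1-\mu_l}\ge\frac t{1-t/q}=\frac{d(n-k)}{\min(k,n-d)}.\tag{9}$$
Lemma 9 gives the first claim, which is trivial for $k=n$.

Letting $n\to\infty$ gives $d/k$. Taking $n=2k-d+1$ gives at least $d(m+1)/(2m+1)^2\ge d/(4(m+1))$, where $m=k-d$. ∎

## 6. Proof of Theorem 4

We draw a large unlabeled pool by the leveraged volume sampling of [DWH], and then apply Theorem 1 to the pool.

By a linear change of features, assume $\mathbb Exx^\top=I$. For the analysis, subtract $x^\top\beta^*$ from $y$. Then $\beta^*=0$, $\mathbb Exy=0$ and $L(\beta)=\mathbb Ey^2+\|\beta\|^2$.

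Reweight the law of $(\omega,y)$ by the density $q=\|x\|^2/d$, and put $v=x/\sqrt q$ and $z=y/\sqrt q$. Under the new law,
$$\|v\|^2=d,\qquad\mathbb Evv^\top=I,\qquad\mathbb Evz=0,\qquad\ell:=\mathbb Ez^2\le L(\beta^*).$$
Let $P$ be the law of $N>k$ independent copies. Arrange them as $V\in\mathbb R^{N\times d}$ and $\mathbf z\in\mathbb R^N$.

Write $(N)_p=N(N-1)\cdots(N-p+1)$. For i.i.d. square-integrable pairs $(a_i,a_i')$ of vectors in $\mathbb R^p$,
$$\mathbb E\det\sum_{i=1}^Na_ia_i'^\top=(N)_p\det\mathbb E\,a_1a_1'^\top.\tag{10}$$
To see this, expand by multilinearity in the columns. Terms with a repeated index vanish, and the other terms factor by independence.

Let $Q$ have density $\det(V^\top V)/(N)_d$ with respect to $P$. By (10), $Q$ is a probability measure. Its density does not involve the labels, so their conditional law is unchanged. Under $Q$, $V$ has rank $d$ almost surely.

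Let $\tilde\beta$ and $R$ be the least-squares solution and optimal loss of $(V,\mathbf z)$. Put $G=(V^\top V)^{-1}$ and $T=\operatorname{tr}G$. Let $V_a$ be $V$ with column $a$ replaced by $\mathbf z$. When $V$ has rank $d$,
$$\begin{aligned}\det(V^\top V)\,\tilde\beta_a&=\det(V^\top V_a),\\\det(V^\top V)\,R&=\det\big([V,\mathbf z]^\top[V,\mathbf z]\big),\\\det(V^\top V)\,(\tilde\beta_a^2+RG_{aa})&=\det(V_a^\top V_a).\end{aligned}$$
The first identity is Cramer's rule. The other two are the base-times-height formula for Gram determinants. In the third, the columns other than $a$ have Gram determinant $G_{aa}\det(V^\top V)$, and $\mathbf z$ has squared distance $R+\tilde\beta_a^2/G_{aa}$ from their span.

When $V$ has smaller rank, the first two right sides vanish and the third is nonnegative. Hence (10) yields
$$\mathbb E_Q\tilde\beta=0,\qquad\mathbb E_QR=(N-d)\ell,\qquad\mathbb E_Q\big[\|\tilde\beta\|^2+RT\big]\le d\ell.$$
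Since $T\ge d^2/\operatorname{tr}(V^\top V)=d/N$, it follows that $\mathbb E_Q\|\tilde\beta\|^2\le d^2\ell/N$.

Apply Theorem 1 to $V$ with $B=I$, and query only the $k$ surviving points. The result $\hat\beta$ is the weighted least-squares fit with weights $w_i/q(\omega_i)$. Its conditional mean given $(V,\mathbf z)$ is $\tilde\beta$. So $\mathbb E\hat\beta=0$, and
$$\mathbb E\|\hat\beta\|^2\le\mathbb E_Q\|\tilde\beta\|^2+\frac{\mathbb E_Q[RT]}{k-d+1}\le\Big(\frac{d^2}N+\frac d{k-d+1}\Big)\ell.$$
Take $N\ge d^2/\zeta$. ∎

## 7. Proof of Theorem 5

**Existence.** Let the columns of $X$ be the top $d$ right singular vectors of $A$, and take $B=M=I$. Regard each row of $A$ as a label vector. Their optimal losses sum to $R_0=\|A-A_d\|_F^2$.

The same $W_k$ serves all these label vectors. Their fitted values form the matrix
$$\hat A=AW_kX(X^\top W_kX)^{-1}X^\top.$$
It has rank at most $d$, and its columns lie in the span of the $k$ selected columns of $A$. Summing (1) over the rows of $A$ proves the bound in expectation, and hence for some outcome.

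**Derandomization.** Let $k>d$. If $R_0=0$, any admissible support of size $k$ works. Otherwise use the moves of §4 with $h=1/(3n)$.

Sum $\Phi^h$ over the rows of $A$. Its initial value is $\Phi^h_0=(1+h)\,c(n,d,k)\,dR_0>0$. After $t$ steps define
$$\Psi=\frac{\Phi^h}{\Phi^h_0}+\frac h{Hn}\big(t+H(|S|-k)\big).$$
By §4, neither term increases in expectation. So one of the at most $2n$ available moves does not increase $\Psi$. Evaluate them all and take such a move.

Then $\Psi\le1+h$ throughout. The procedure therefore stops within $Hn(1+h)/h=O(dn^3)$ steps, with excess error at most $(1+h)^2c(n,d,k)\,dR_0$. Since $(1+h)^2\le1+1/n$ and $\frac{n-k}{n-d}\le1-1/n$, this is at most $dR_0/(k-d+1)$.

**Lower bound.** Take $X$ as in (9) and $A=(I+aXX^\top)^{1/2}$, so that $\|A-A_d\|_F^2=n-d$. By the Schur complement formula, projecting $A$ onto its columns in $S$ has squared error
$$\operatorname{tr}\Big(I-\frac a{1+a}X_{S^c}X_{S^c}^\top\Big)^{-1}.$$
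As $a\to\infty$, this tends to $n-k+\sum_l\mu_l/(1-\mu_l)$. For $n=2k-d+1$ and $m=k-d$, inequality (9) shows that the limiting ratio is at least
$$\frac{m+1}{2m+1}\Big(1+\frac d{2m+1}\Big)\ge\frac14\cdot\frac{k+1}{k+1-d}.\qquad∎$$

## 8. Limitations

For prediction loss ($B=M$), our upper and lower bounds coincide when $d=1$ or $n=k+1$. We do not determine the exact constant for that loss in general. The sampler economizes on labels, not on time: it reads all of $X$ and is slower than solving the full least-squares problem.
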